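\documentclass[10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\en}{\mathbf{e}_n}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\tu}{\tilde u}
\newcommand{\tK}{\tilde K}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

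\title{Partial regularity of the jump and crease sets of\\ Blake--Zisserman minimizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the free discontinuity set of a local minimizer of the Blake--Zisserman functional is a $C^{1,\gamma}$ hypersurface outside a relatively closed set of zero $(n-1)$-dimensional measure.
The result holds in every dimension $n\geq2$, for bounded data, and for all jump and crease weights with $0<\beta\leq\alpha<2\beta$. The crease set is regular almost everywhere also when $\alpha=2\beta$.
The main tool is a limit construction taken from the analysis of adaptive nonconforming finite element methods. A function with small discontinuity set agrees with an $H^2$ function on the region where a suitable sequence of meshes is refined indefinitely.
We combine this with separating sets built from the function and its gradient, and with competitors that keep the function continuous across a moving crease, to prove the decay of an excess.
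\end{abstract}

\tableofcontents

\section{Introduction}
We are concerned with the regularity of the free discontinuities of minimizers of the Blake--Zisserman functional
\begin{equation}\label{eq:BZ}
\cE(v;\Om)\coloneqq\int_\Om\left[\abs{\nabla^2v}^2+\mu\abs{v-g}^2\right]+\alpha\Hn(S_v)+\beta\Hn(S_{\nabla v}\setminus S_v),
\end{equation}
where $\Om\subset\R^n$, $n\geq2$, is bounded and open, where $g\in L^\infty(\Om)$, and where $\mu>0$ and $0<\beta\leq\alpha\leq2\beta$.
The function $v$ may be discontinuous on the \emph{jump set} $S_v$, and its gradient may also be discontinuous on the \emph{crease set} $S_{\nabla v}\setminus S_v$. Neither set is prescribed.
The functional was proposed in~\cite{BZ} for visual reconstruction. Unlike the first-order Mumford--Shah functional, it detects creases and does not break steep ramps into steps. It can also be read as the energy of a thin plate that may crack or fold.

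The mathematical theory of~\eqref{eq:BZ} is largely due to Carriero, Leaci \& Tomarelli; see the survey~\cite{CLT15}.
They proved that weak minimizers exist in every dimension~\cite{CLT96}. In the plane they showed that the discontinuity set is essentially closed~\cite{CLT97} and satisfies density estimates~\cite{CLT11}.
An elliptic approximation was studied by Ambrosio, Faina \& March~\cite{AFM}.
These results say that the discontinuity set is rectifiable, but not that any part of it is smooth. Smoothness enters as a hypothesis when the Euler conditions along jumps and creases are derived~\cite{CLT08}.
As far as we are aware, partial regularity of the discontinuity set has remained open, even for $n=2$.

Much more is known for first-order problems.
For the Mumford--Shah functional, regularity almost everywhere was proved by David~\cite{David96} in the plane, see also Bonnet~\cite{Bonnet}, and by Ambrosio, Fusco \& Pallara~\cite{AFP97} in all dimensions. A proof of the planar Mumford--Shah conjecture has recently been announced~\cite{Deangelis}.
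For the Griffith energy of linearized fracture, regularity is known in the plane~\cite{BIL,FLS}. In higher dimensions there is a regularity theorem under a separation hypothesis~\cite{LL}, and uniform rectifiability was recently obtained in~\cite{Labourie}.
The functional~\eqref{eq:BZ} has two features that are absent from these problems.
First, a crease cannot be moved independently of the function, because any mismatch of the two traces turns it into a more expensive jump.
Second, a jump can be imitated by two nearby creases joined by a steep affine ramp, which carries no bulk energy.

In this paper we prove the analogue for~\eqref{eq:BZ} of the theorem of David and of Ambrosio, Fusco \& Pallara.
If $\alpha<2\beta$, then in every dimension the discontinuity set of a local minimizer is a $C^{1,\gamma}$ hypersurface outside a relatively closed $\Hn$-null set. No connectedness or separation is assumed.
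At the endpoint $\alpha=2\beta$ we prove regularity at almost every crease point, and leave the jump points open.

Our starting point is an idea of Kawecki \& Smears~\cite{KS}, who analysed the limit spaces of adaptive discontinuous Galerkin methods, building on~\cite{KG,MSV}.
A sequence of meshes splits a domain into elements that are never refined and a remainder where the mesh-size vanishes.
In~\cite{KS}, functions with jumps in their values and gradients are modified by gluing local polynomial approximations on the never-refined elements, and are thereby shown to agree with $H^2$ functions on the remainder.
Here the function is given, and we let its discontinuity set drive the refinement.
Applied on each side of a Lipschitz graph, this replaces a minimizer by a pair of $H^2$ functions outside a set whose volume is of higher order than the excess.
The construction is also related to the decompositions of Whitney and Calder\'on--Zygmund, and first-order counterparts are found in~\cite{CCS,CCI,CFI}. The local estimate in it adapts the slicing argument of~\cite{CCF}.

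The rest of the proof follows De Giorgi's scheme of excess decay by compactness, see~\cite{Maggi}, and uses the device of filling holes by level sets from~\cite{David96,Rigot}.
To handle steep ramps we use two separating sets. One contains the region of large gradient and the other avoids it, so that a crease lies on at most one of the two boundaries.
To handle creases we take as the competing interface the set where the two competing $H^2$ functions coincide. This set is very flat because the rescaled jump of the gradient is large.
The continuity constraint then disappears in the limit, and both cases lead to two uncoupled plates with free edges.

Section~\ref{sec:notation} fixes the notation, and Section~\ref{sec:problem} states the main result, Theorem~\ref{thm:main}.
The limit mesh is analysed in Section~\ref{sec:mesh}.
Section~\ref{sec:excess} introduces the excess and the separating sets, and Section~\ref{sec:limit} identifies the limit problem and completes the proof.

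\section{Notation}\label{sec:notation}
We write $x=(x',x_n)\in\R^{n-1}\times\R$ and $\pi(x)=x'$, and $\en$ is the last coordinate vector.
Balls in $\R^n$ are denoted by $B(x,r)$, with $B_r=B(0,r)$, and balls in $\R^{n-1}$ carry a prime.
We set $\cC_r\coloneqq B'_r\times(-r,r)$ and $\cC_r^\pm\coloneqq\cC_r\cap\{\pm x_n>0\}$.
The graph of $f\colon\R^{n-1}\to\R$ is $\Gamma_f$. Lebesgue measure in $\R^n$ or $\R^{n-1}$ is $\abs{\cdot}$, and $\norm{\cdot}_U$ is the norm of $L^2(U)$.
For a cube $Q$, its side length is $\ell_Q$ and $\lambda Q$ is the concentric cube of side $\lambda\ell_Q$.
The notation $a\lesssim b$ means $a\leq Cb$ with $C$ depending at most on $n$, $\alpha$, $\beta$, $\mu$ and $\norm{g}_{L^\infty}$.

We use two standard inequalities. If $a$ is affine and $\abs{a}\leq t$ on a subset of a cube $Q$ of measure at least $c\abs{Q}$, then
\begin{equation}\label{eq:remez}
\sup\nolimits_Q\abs{a}\leq C(n,c)\,t,
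\end{equation}
because $\{\abs{a}\leq t\}$ is a slab of width $2t/\abs{\nabla a}$.
Next, let $\cM$ be the centred maximal operator on $\R^{n-1}$. If $h$ has bounded variation on a ball and $\abs{Dh}$ is extended by zero, then, for $y$ and $z$ outside a null set,
\begin{equation}\label{eq:maximal}
\abs{h(y)-h(z)}\lesssim\abs{y-z}\big(\cM\abs{Dh}(y)+\cM\abs{Dh}(z)\big);
\end{equation}
see the proof of~\cite[Theorem~5.34]{AFP}.

\subsection{Functions with jumps and creases}
Let $U$ be bounded and open. A function $v$ belongs to $GSBV(U)$ if all its truncations belong to $SBV_{\rm loc}(U)$.
Its approximate gradient is $\nabla v$, and $S_v$ is the set of points where $v$ has no approximate limit in $[-\infty,\infty]$.
If the components of $\nabla v$ are also in $GSBV(U)$, we write $\nabla^2v\coloneqq\nabla(\nabla v)$, we let $S_{\nabla v}$ be the union of their discontinuity sets, and we put $\Sigma_v\coloneqq S_v\cup S_{\nabla v}$. The energy space is
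\[
\cA(U)\coloneqq\big\{v\in L^2(U)\cap GSBV(U)\colon\nabla v\in GSBV(U)^n,\ \norm{\nabla^2v}_U+\Hn(\Sigma_v)<\infty\big\}.
\]
It contains $H^2(U)$. It is invariant under rotations, since the $GSBV$ functions with square-integrable gradient and discontinuity set of finite measure form a vector space~\cite[Section~2]{DFT}.
The following properties of $v\in\cA(U)$ are obtained by applying the $BV$ theory of~\cite[Chapter~3]{AFP} to truncations.

\paragraph{Locality.}
If two functions agree on a measurable set, then so do their gradients and Hessians, almost everywhere. Gluing two members of $\cA(U)$ along a set of finite perimeter gives a member of $\cA(U)$.

\paragraph{Slicing.}
Fix a unit vector $\xi$. Almost every line parallel to $\xi$ meets $\Sigma_v$ in a finite set. On its segments in $U\setminus\Sigma_v$, the function $\nabla v$ is of class $H^1$, and $v$ is of class $H^2$ with derivatives $\nabla v\cdot\xi$ and $\xi\cdot\nabla^2v\,\xi$. On its segments in $U\setminus S_v$, the function $v$ is continuous.
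This follows from~\cite[Theorems~3.107 and~3.108]{AFP}, used first for $\nabla v$ and then for $v$.

\paragraph{Traces.}
The set $\Sigma_v$ is countably rectifiable, and at $\Hn$-a.e.\ point of it $v$ and $\nabla v$ have approximate limits $v^\pm$ and $\nabla v^\pm$ from the two sides of the tangent plane.
They are finite almost everywhere, because they agree with the one-sided limits along almost every transversal line.
We have $v^+\neq v^-$ a.e.\ on $S_v$, and $\nabla v^+\neq\nabla v^-$ a.e.\ on $\Sigma_v\setminus S_v$.

\subsection{Sets of finite perimeter}
The reduced boundary of $E$ is $\p^*E$, with outer normal $\nu_E$.
We say that a set $E$ of finite perimeter \emph{separates $\cC_r$ at height $\delta<r$} if $\{x_n<-\delta\}\subset E\subset\{x_n\leq\delta\}$ within $\cC_r$.
The divergence theorem then gives
\begin{equation}\label{eq:flux}
\int_{\p^*E\cap\cC_r\cap\pi^{-1}(Y)}\nu_E\cdot\en=\abs{Y},
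\qquad
\Hn\big(\p^*E\cap\cC_r\cap\pi^{-1}(Y)\big)=\abs{Y}+\frac12\int_{\p^*E\cap\cC_r\cap\pi^{-1}(Y)}\abs{\nu_E-\en}^2
\end{equation}
for every Borel set $Y\subset B'_r$.

\section{Variational formulation of the problem and main result}\label{sec:problem}
\subsection{Local minimizers}
For a Borel set $A$, let $\cE(v;A)$ be the part of the energy~\eqref{eq:BZ} carried by $A$, and let $\cG(v;A)$ be the same quantity without the term $\mu\abs{v-g}^2$.
Throughout, $u\in\cA(\Om)$ is a \emph{local minimizer}. This means that $\cE(u;B)\leq\cE(v;B)$ for every ball $B\Subset\Om$ and every $v\in\cA(\Om)$ with $\{v\neq u\}\Subset B$.
Minimizers exist by~\cite{CLT96}.
Replacing $u$ by zero in a ball gives
\begin{equation}\label{eq:upper}
\cE(u;B(x,r))\leq\Lambda r^{n-1}\qquad\text{if }B(x,r)\Subset\Om,\ r\leq1,
\end{equation}
with $\Lambda\lesssim1$.
We define the discontinuity set $K$ as the support in $\Om$ of the restriction of $\Hn$ to $\Sigma_u$. Lemma~\ref{lem:density} shows that $K$ and $\Sigma_u$ differ by an $\Hn$-null set.

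\paragraph{Rescaling.}
Given $B(x,r)\Subset\Om$ and an orthogonal matrix $R$, we set
\begin{equation}\label{eq:rescale}
\tu(y)\coloneqq r^{-3/2}u(x+rRy),\qquad\tilde g(y)\coloneqq g(x+rRy),\qquad\tK\coloneqq r^{-1}R^\top(K-x).
\end{equation}
Then $\tu$ is a local minimizer in $B_1$ of
\[
\cE_r(v;A)\coloneqq\cG(v;A)+\mu r\int_A\abs{r^{3/2}v-\tilde g}^2,
\]
and $\cE_r(\tu;B_s)=r^{1-n}\cE(u;B(x,sr))$. The next lemma allows competitors that match $\tu$ only outside a small set.

\begin{lemma}[Comparison]\label{lem:comparison}
For $v\in\cA(\cC_{1/4})$ and $0<s'<s''<1/4$, there is $t\in(s',s'')$ such that
\[
\cE_r(\tu;\cC_t)\leq\cE_r(v;\cC_t)+\frac{\alpha}{s''-s'}\,\big\lvert\{v\neq\tu\}\cap(\cC_{s''}\setminus\cC_{s'})\big\rvert.
\]
\end{lemma}
\begin{proof}
Let $v_t$ equal $v$ in $\cC_t$ and $\tu$ elsewhere.
Almost every point of $\{v=\tu\}$ lies outside $\Sigma_{\tu}$ and is a density point of $\{v=\tu,\ \nabla v=\nabla\tu\}$. Such a point is not in $\Sigma_{v_t}$ for any $t$.
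For a.e.\ $t$ we therefore have $\cE_r(v_t;\p\cC_t)\leq\alpha\Hn(\{v\neq\tu\}\cap\p\cC_t)$.
Choose $t$ by the coarea formula and compare $\tu$ with $v_t$.
\end{proof}

\paragraph{Cut-off functions.}
Suppose that $W_k\rightharpoonup W$ in $H^2(\cC_{1/4})$, and that the measures $\abs{\nabla^2W_k}^2\mathrm{d}x$ converge weakly-$*$ to a measure that does not charge $\p\cC_s$. Let $Z-W\in C_0^\infty(\cC_s)$.
For $s''\in(s,1/4)$ put $s'=(s+s'')/2$, and take $\zeta\in C^\infty_0(\cC_{s'};[0,1])$ with $\zeta=1$ on $\cC_s$. Then
\begin{equation}\label{eq:cutoff}
Z_k\coloneqq\zeta Z+(1-\zeta)W_k\quad\text{satisfies}\quad\lim_{s''\downarrow s}\limsup_{k\to\infty}\int_{\cC_{s''}\setminus\cC_s}\abs{\nabla^2Z_k}^2=0.
\end{equation}
Indeed, the derivatives of $\zeta$ multiply only $W-W_k$ and its gradient, which tend to zero in $L^2$.

\subsection{Main result}
We call $x_0\in K$ \emph{regular} if, in a neighbourhood of $x_0$, the set $K$ is a hypersurface of class $C^{1,\gamma}$ with $\gamma\coloneqq1/(4n+4)$, and $u$ is of class $C^{1,1/2}$ up to $K$ from each side.

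\begin{theorem}\label{thm:main}
Let $n\geq2$, $0<\beta\leq\alpha\leq2\beta$ and $g\in L^\infty(\Om)$, and let $u$ be a local minimizer of~\eqref{eq:BZ}.
\begin{enumerate}
\item[(i)] $\Hn$-almost every $x_0\in\Sigma_u\setminus S_u$ is regular. If $\beta<\alpha$, then near almost every such point $u$ is continuous and $K$ is of class $C^{1,1/2}$.
\item[(ii)] If $\alpha<2\beta$, then $\Hn$-almost every $x_0\in S_u$ is regular and has a neighbourhood in which $K=S_u$.
\end{enumerate}
In particular, if $\alpha<2\beta$, then the points of $K$ that are not regular form a relatively closed subset of $\Om$ of zero $\Hn$-measure.
\end{theorem}

We have not tried to optimize the exponent $\gamma$.

\section{Analysis of the limit mesh}\label{sec:mesh}
Set $L\coloneqq\ell_0\coloneqq1/(32\sqrt n)$. In Sections~\ref{sec:cubes} and~\ref{sec:limitfunction}, the function $f\colon\R^{n-1}\to\R$ is $L$-Lipschitz, and
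\[
U\coloneqq B_1\cap\{x_n>f(x')\},\qquad V\coloneqq U\cap B_{3/4},\qquad v\in\cA(U),\qquad\Hn(\Sigma_v)\leq\eta_0\coloneqq\theta\ell_0^{n-1}.
\]
The constant $\theta=\theta(n)>0$ is fixed in Lemma~\ref{lem:affine}.

\subsection{Never-refined cubes}\label{sec:cubes}
Consider the dyadic cubes of side $2^{-j}\ell_0$, where $j\geq0$ is the \emph{level}.
A half-open dyadic cube $Q$ is \emph{crowded} if $\Hn(\Sigma_v\cap Q)>\theta\ell_Q^{n-1}$. No cube of level zero is crowded.
Let $\omega$ be the union of the interiors of the cubes $45Q$, with $Q$ crowded.
It suffices to take the maximal crowded cubes. These are disjoint, so their side lengths satisfy $\sum\ell_Q^{n-1}\leq\theta^{-1}\Hn(\Sigma_v)$. Hence
\begin{equation}\label{eq:omega}
\abs{\pi(\omega)}\lesssim\Hn(\Sigma_v),\qquad\abs{\omega}\lesssim\Hn(\Sigma_v)^{n/(n-1)}.
\end{equation}
Let $\cT_0$ be the mesh of $\R^n$ by closed cubes of level zero. We obtain $\cT_{k+1}$ from $\cT_k$ by dividing into $2^n$ children each $Q$ with $15Q\not\subset\omega$.
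The never-refined cubes then fill $\omega$, while the mesh-size tends to zero at every point outside $\omega$.

We call $Q\in\cT_k$ \emph{active} if $\frac32Q$ meets $V$. To an active cube with centre $c$ we attach the box
\[
P_Q\coloneqq\operatorname{int}(13Q)\cap\{x_n>c_n+\ell_Q\}.
\]

\begin{lemma}\label{lem:mesh}
The side lengths of touching cubes of $\cT_k$ differ by a factor of at most two.
The boxes of the active cubes of $\cT_k$ lie in $U$, their overlap is bounded in terms of $n$, and
\begin{equation}\label{eq:notcrowded}
\Hn(\Sigma_v\cap P_Q)\leq13^n\theta\ell_Q^{n-1}.
\end{equation}
\end{lemma}
\begin{proof}
Suppose that $Q,Q'\in\cT_k$ touch and $\ell_{Q'}\geq4\ell_Q$. Then $Q'$ has been left unrefined, so $15Q'\subset\omega$.
The parent $\hat Q$ of $Q$ satisfies $15\hat Q\subset15Q'$, although it was refined. This is a contradiction.

Let $Q$ be active and $z\in\frac32Q\cap V$. Every $x\in13Q$ satisfies $\abs{x-z}\leq8\sqrt n\,\ell_Q$. Thus $x\in B_1$ and $f(x')\leq f(z')+\ell_Q/4<c_n+\ell_Q$, which shows that $P_Q\subset U$.

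The boxes of any one level have bounded overlap.
If the level of $Q$ is neither $0$ nor $k$, then $15Q\subset\omega$ and $15\hat Q\not\subset\omega$. The distance from any point of $13Q$ to $\R^n\setminus\omega$ is then comparable to $\ell_Q$.
So the boxes containing a given point belong to boundedly many levels.

Finally, $13Q$ consists of $13^n$ dyadic cubes $Q'$ of side $\ell_Q$. None is crowded if the level is zero.
If the level is positive and some $Q'$ were crowded, then $15\hat Q\subset31Q\subset43Q'\subset\omega$, which is impossible. This proves~\eqref{eq:notcrowded}.
\end{proof}

\subsection{Approximation by affine functions and the limit function}\label{sec:limitfunction}
For an active cube we put $m_Q\coloneqq\ell_Q^{-n/2}\norm{\nabla^2v}_{P_Q}$.

\begin{lemma}[Approximation by affine functions]\label{lem:affine}
There are $\theta$ and $C$, depending only on $n$, such that every active cube $Q$ admits an affine function $a_Q$ with
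\begin{equation}\label{eq:affine}
\big\lvert\{x\in P_Q\colon\abs{v-a_Q}>C\ell_Q^2m_Q\}\big\rvert\leq2^{-n-2}\abs{Q}.
\end{equation}
\end{lemma}
\begin{proof}
By scaling we may take $\ell_Q=1$. Write $P=P_Q$ and $\rho(x,z)=v(x+z)-v(x)-\nabla v(x)\cdot z$.
Fix $z\neq0$. By~\eqref{eq:notcrowded}, the points $x\in P$ for which $x+\R z$ meets $\Sigma_v\cap P$ have measure $\lesssim\theta$.
For almost every other $x\in P\cap(P-z)$, slicing and convexity give
\[
\abs{\rho(x,z)}\lesssim\int_0^1\abs{\nabla^2v(x+tz)}\,\mathrm{d}t.
\]
The integral of the right-hand side over $P\cap(P-z)$ is $\lesssim m_Q$.
By Chebyshev's inequality, $\abs{\rho(\cdot,z)}>Cm_Q$ on a set of measure $\lesssim\theta+C^{-1}$; this is also true if $m_Q=0$.
Integrating in $z$ and using Fubini's theorem, we find $x\in P$ for which $a_Q(y)\coloneqq v(x)+\nabla v(x)\cdot(y-x)$ has an exceptional set of measure $\lesssim\theta+C^{-1}$.
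It remains to take $\theta$ small and $C$ large.
\end{proof}

The following theorem plays the part of the result of~\cite{KS} that functions in the second-order limit space agree with $H^2$ functions on the indefinitely refined region.

\begin{theorem}[The limit function]\label{thm:limit}
There is $w\in H^2_{\rm loc}(V)$ such that $w=v$ a.e.\ in $V\setminus\omega$ and $\norm{\nabla^2w}_V\lesssim\norm{\nabla^2v}_U$.
\end{theorem}
\begin{proof}
\emph{Step~1. Construction on $\cT_k$.}
Take bump functions that equal one on $Q$ and are supported in the interior of $\frac32Q$, and divide them by their sum.
By Lemma~\ref{lem:mesh}, this gives a smooth partition of unity $\{\varphi_Q\}_{Q\in\cT_k}$ with $\abs{\nabla^j\varphi_Q}\lesssim\ell_Q^{-j}$ for $j\leq2$, in which $\varphi_Q$ vanishes on all cubes that do not touch $Q$.
Define $w_k\coloneqq\sum_Q\varphi_Qa_Q$ on $V$, where only active cubes contribute.

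\emph{Step~2. Bound on the Hessians.}
Let $Q$ and $Q'$ be touching active cubes with $\ell_Q\leq\ell_{Q'}$. The interior of $Q+4\ell_Q\en$ lies in $P_Q\cap P_{Q'}$.
By~\eqref{eq:affine}, at least half of it avoids both exceptional sets. Hence~\eqref{eq:remez} gives
\[
\abs{a_Q-a_{Q'}}+\ell_Q\abs{\nabla(a_Q-a_{Q'})}\lesssim\ell_Q^2(m_Q+m_{Q'})\qquad\text{on }Q\cup Q'.
\]
On $Q\cap V$ we have $w_k=a_Q+\sum_{Q'}\varphi_{Q'}(a_{Q'}-a_Q)$. Therefore $\norm{\nabla^2w_k}^2_{Q\cap V}\lesssim\sum_{Q'}\norm{\nabla^2v}^2_{P_{Q'}}$, the sum being over the active cubes that touch $Q$.
The bounded overlap of the boxes gives $\norm{\nabla^2w_k}_V\lesssim\norm{\nabla^2v}_U$.

\emph{Step~3. Identification of the limit.}
If $x\in V\cap\omega$, then the cubes containing $x$ and their neighbours are eventually never refined, so $w_k(x)$ is eventually constant.
Let $x\in V\setminus\omega$ be a point of approximate continuity of $v$ and a Lebesgue point of $\abs{\nabla^2v}^2$.
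The cubes $Q\in\cT_k$ with $\varphi_Q(x)\neq0$ have level $k$ or $k-1$, so $\ell_Q^2m_Q\to0$ for these cubes.
By~\eqref{eq:affine} and approximate continuity, $\abs{a_Q-v(x)}=o(1)$ on half of $P_Q$, and then on all of $13Q$ by~\eqref{eq:remez}. Thus $w_k(x)\to v(x)$.

We have shown that $w_k$ converges a.e.\ to a finite function $w$ that equals $v$ outside $\omega$.
On a ball contained in $V$, the functions $w_k$ are bounded in $H^2$ after subtraction of affine functions. These affine functions are themselves bounded, by Rellich's theorem and the pointwise convergence.
The claim now follows from weak compactness and lower semicontinuity.
\end{proof}

\begin{corollary}\label{cor:extension}
Suppose also that either $\abs{f}\leq1/10$ on $B_1'$ or $f\equiv-1$. Then there are an affine function $a$ and $W\in H^2(\cC_{1/4})$ such that
\[
v=a+W\quad\text{a.e.\ in }(U\cap\cC_{1/4})\setminus\omega,\qquad\norm{W}_{H^2(\cC_{1/4})}\lesssim\norm{\nabla^2v}_U.
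\]
\end{corollary}
\begin{proof}
The set $U\cap\cC_{1/2}\subset V$ is a uniformly bi-Lipschitz image of a cylinder. Two applications of Poincar\'e's inequality give an affine $a$ with $\norm{w-a}_{H^2(U\cap\cC_{1/2})}\lesssim\norm{\nabla^2v}_U$.
Multiply $w-a$ by a function in $C_0^\infty(\cC_{1/2})$ that equals one on $\cC_{1/4}$. Then apply Stein's extension operator for the Lipschitz epigraph $\{x_n>f(x')\}$, whose norm depends only on $n$ and $L$~\cite[Chapter~VI]{Stein}.
\end{proof}

\subsection{Density bounds}
We need a lower density bound in order to control the height of $K$. In the plane it is due to~\cite{CLT97,CLT11}.
We include a proof for general $n$, which follows the scheme of De Giorgi, Carriero \& Leaci~\cite{DCL}.

\begin{lemma}\label{lem:density}
There is $\eta_1>0$ such that $\Hn(K\cap B(x,r))\gtrsim r^{n-1}$ whenever $x\in K$, $r\leq\eta_1$ and $B(x,r)\Subset\Om$.
Moreover $\Hn(K\triangle\Sigma_u)=0$, and $u$ is locally of class $H^2$ and $C^{1,1/2}$ in $\Om\setminus K$.
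\end{lemma}
\begin{proof}
Put $e(x,r)\coloneqq r^{1-n}\cE(u;B(x,r))+r$.

\emph{Step~1. Decay.}
We claim that there are $\tau_0\in(0,1/16)$ and $\eta_1\in(0,1)$ such that
\begin{equation}\label{eq:decay0}
r\leq\eta_1\ \text{ and }\ \Hn(\Sigma_u\cap B(x,r))\leq\eta_1r^{n-1}\quad\Longrightarrow\quad e(x,\tau_0r)\leq\tfrac12e(x,r).
\end{equation}
Fix $\tau_0$ and suppose that~\eqref{eq:decay0} fails on balls $B(x_k,r_k)$ with $\eta_1=1/k$. Let $e_k=e(x_k,r_k)$, and let $\tu_k$ be the rescaled functions.
Corollary~\ref{cor:extension} with $f\equiv-1$ gives $\tu_k=a_k+\sqrt{e_k}\,W_k$ in $\cC_{1/4}\setminus\omega_k$, where $\norm{W_k}_{H^2}\lesssim1$.
Since $\Hn(\Sigma_{\tu_k}\cap B_1)\leq\min\{1/k,e_k/\beta\}$, the bound~\eqref{eq:omega} shows that $\abs{\omega_k}\to0$ and $\abs{\omega_k}=o(e_k)$.
Along a subsequence, $W_k\rightharpoonup W$ in $H^2$ and the measures $\abs{\nabla^2W_k}^2\mathrm{d}x$ converge weakly-$*$.

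For $\psi\in C_0^\infty(\cC_{1/4})$, the first variation gives
\[
\int\nabla^2\tu_k:\nabla^2\psi=-\mu r_k^{5/2}\int(r_k^{3/2}\tu_k-\tilde g_k)\psi=O(r_k^2\sqrt{e_k}).
\]
The difference $e_k^{-1/2}\nabla^2\tu_k-\nabla^2W_k$ is bounded in $L^2$ and vanishes outside $\omega_k$, so it tends weakly to zero.
Hence $W$ is biharmonic, and $\abs{\nabla^2W}\lesssim1$ on $\cC_{1/8}$.
Also $r_k^4\norm{\tu_k}^2_{B_1}\lesssim e_k$, so that $r_k^4\sup_{\cC_{1/4}}a_k^2\lesssim e_k$ by~\eqref{eq:remez}.

Choose $s\in(\tau_0,2\tau_0)$ for which~\eqref{eq:cutoff} applies with $Z=W$, and use Lemma~\ref{lem:comparison} with $v=a_k+\sqrt{e_k}\,Z_k$.
The last term in that lemma is $o(e_k)$, and the fidelity term of $v$ on $\cC_{s''}$ is $\lesssim(s'')^ne_k+o(e_k)$.
Letting $k\to\infty$ and then $s''\downarrow s$, we obtain $\limsup_k\cE_{r_k}(\tu_k;\cC_s)/e_k\lesssim\tau_0^n$.
Thus $\limsup_ke(x_k,\tau_0r_k)/e_k\lesssim\tau_0$, which is a contradiction if $\tau_0$ was chosen small enough.

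\emph{Step~2. Iteration.}
Fix $m$ with $2^{-m}(\Lambda+1)\leq\beta\eta_1$, and suppose that $r\leq\eta_1$ and $\Hn(\Sigma_u\cap B(x,r))\leq\eta_1(\tau_0^mr)^{n-1}$.
Then~\eqref{eq:decay0} can be applied $m$ times, and with~\eqref{eq:upper} it gives $e(x,\tau_0^mr)\leq\beta\eta_1$.
This inequality implies the hypothesis of~\eqref{eq:decay0}, so the iteration continues indefinitely and $\Sigma_u$ has density zero at $x$.

Consequently $\Hn(\Sigma_u\cap B(x,r))\gtrsim r^{n-1}$ at all points of positive upper density. These points are dense in $K$, so the bound holds throughout $K$.
Since $\Sigma_u$ has density zero at $\Hn$-a.e.\ point outside $\Sigma_u$, we get $\Hn(K\triangle\Sigma_u)=0$.
In balls disjoint from $K$, Theorem~\ref{thm:limit} applies with $\omega=\emptyset$, so $u$ is locally of class $H^2$. The bound~\eqref{eq:upper} and Morrey's theorem then show that $\nabla u$ is locally of class $C^{0,1/2}$.
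\end{proof}

\section{The excess, separating sets and Lipschitz approximation}\label{sec:excess}
We treat the two parts of Theorem~\ref{thm:main} together.
In the \emph{crease case} we set $\sigma\coloneqq\beta$. In the \emph{jump case} we set $\sigma\coloneqq\alpha$ and assume that $\alpha<2\beta$.

\subsection{The excess and the height bound}
\begin{definition}\label{def:excess}
Let $x\in K$ and $B(x,r)\Subset\Om$, let $\nu$ be a unit vector, and rescale as in~\eqref{eq:rescale} with $R\en=\nu$.
The triple $(x,r,\nu)$ has \emph{excess at most $\eps$} if $r\leq\eps^4$ and there is an $L$-Lipschitz function $f$ such that
\begin{equation}\label{eq:excess}
\int_{B_1}\abs{\nabla^2\tu}^2+\Hn(\tK\cap B_1\setminus\Gamma_f)+(\alpha-\sigma)\Hn(S_{\tu}\cap B_1)+\int_{B'_1}\abs{\nabla f}^2\leq\eps.
\end{equation}
For $M\geq1$, the triple is \emph{$M$-nondegenerate} if the points $p^\pm\coloneqq x\pm r\nu/2$ are not in $K$, if $\abs{u(p^\pm)}+\abs{\nabla u(p^\pm)}\leq M$, and if
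\[
\abs{u(p^+)-u(p^-)}\geq M^{-1}\ \text{ (jump case)},\qquad\abs{\nabla u(p^+)-\nabla u(p^-)}\geq M^{-1}\ \text{ (crease case)}.
\]
\end{definition}

\begin{lemma}[Height bound]\label{lem:height}
Let $(x,r,\nu)$ have excess at most $\eps$, with $\eps$ sufficiently small. Then, for $\delta=C\eps^{1/(n+1)}\leq1/10$ with $C\lesssim1$,
\[
\abs{f}<\delta\ \text{ on }B'_1,\qquad\tK\cap B_{3/4}\subset\{\abs{x_n}<\delta\}.
\]
Moreover, with $D^\pm\coloneqq B_{3/4}\cap\{\pm x_n>\delta\}$, we have on $x+rRD^\pm$ the bounds
\begin{equation}\label{eq:osc}
\abs{\nabla u-\nabla u(p^\pm)}\lesssim r^{1/2},\qquad\abs{u-u(p^\pm)}\lesssim r\big(1+\abs{\nabla u(p^\pm)}\big).
\end{equation}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:density} and~\eqref{eq:excess}, every point of $\tK\cap B_{3/4}$, including the origin, is at distance $\lesssim\eps^{1/(n-1)}$ from $\Gamma_f$.
Let $t$ be the largest deviation of $f$ from its mean on $B'_1$. The deviation is at least $t/2$ on a set of measure $\gtrsim t^{n-1}$, so Poincar\'e's inequality gives $t^{n+1}\lesssim\eps$. This proves the first two claims.
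The convex sets $D^\pm$ are thus disjoint from $\tK$. By~\eqref{eq:upper} and Morrey's theorem, the oscillation of $\nabla\tu$ on each of them is $\lesssim1$, and~\eqref{eq:osc} follows.
\end{proof}

\subsection{Separating sets}
The set $\tK$ need not separate $D^+$ from $D^-$. The next lemma fills its holes at a cost that is negligible compared with the excess.

\begin{lemma}\label{lem:separation}
Let $(x,r,\nu)$ be $M$-nondegenerate with excess at most $\eps$, where $\eps$ is small depending on $M$.
There are sets $E_1,E_2$ of finite perimeter in $B_{3/4}$ that contain $D^-$, are disjoint from $D^+$, and satisfy
\begin{equation}\label{eq:holes}
\Hn(B_{3/4}\cap\p^*E_i\setminus\tK)\lesssim M^2\eps^2,\qquad i=1,2.
\end{equation}
In the crease case $E_1=E_2$. In the jump case, $\Hn$-a.e.\ point of $\tK\setminus S_{\tu}$ in $B_{3/4}$ lies on at most one of the two reduced boundaries.
\end{lemma}
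\begin{proof}
Put $\bar u=r^{3/2}\tu$ and $q=r^{1/2}\nabla\tu$. These functions take the original values of $u$ and $R^\top\nabla u$, and
\[
\nabla\bar u=rq,\qquad\norm{\nabla q}_{L^1(B_1)}\lesssim r^{1/2}\leq\eps^2.
\]

\emph{Step~1. The crease case.}
By~\eqref{eq:osc}, there are a unit vector $\xi$ and an interval of length $1/(2M)$ that lies above the values of $\xi\cdot q$ on $D^-$ and below its values on $D^+$.
The coarea formula gives
\[
\int_\R\Hn\big(B_{3/4}\cap\p^*\{\xi\cdot q<t\}\setminus\tK\big)\,\mathrm{d}t\lesssim\eps^2.
\]
We take $E_1=E_2=\{\xi\cdot q<t\}$ for a suitable $t$ in that interval.

\emph{Step~2. The jump case.}
In the same way we find $T\in(M+1,M+2)$ such that $N\coloneqq\{\abs{q}>T\}$ has finite perimeter and $\Hn(B_{3/4}\cap\p^*N\setminus\tK)\lesssim\eps^2$. By~\eqref{eq:osc}, $N$ is disjoint from $D^\pm$.
After changing the sign of $\bar u$ if necessary, an interval of length $1/(2M)$ lies above the values of $\bar u$ on $D^-$ and below its values on $D^+$.
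Let $N^0$ be the set where $N$ has density zero. Since $\abs{\nabla\bar u}\leq r(M+2)$ a.e.\ on $N^0$, the coarea formula gives $t$ in this interval such that $\{\bar u<t\}$ has finite perimeter and
\[
\Hn\big(B_{3/4}\cap N^0\cap\p^*\{\bar u<t\}\setminus\tK\big)\lesssim M^2r.
\]
By avoiding countably many values of $t$, we also ensure that the approximate limit of $\bar u$ differs from $t$ at a.e.\ point of $\tK\setminus S_{\tu}$. Set
\[
E_1\coloneqq\{\bar u<t\}\cup N,\qquad E_2\coloneqq\{\bar u<t\}\setminus N.
\]
Up to null sets, both boundaries lie in $\p^*N\cup(N^0\cap\p^*\{\bar u<t\})$, which gives~\eqref{eq:holes}.
At a.e.\ point of $\tK\setminus S_{\tu}$ the set $\{\bar u<t\}$ has density one or zero. In the first case $E_1$ has density one, and in the second case $E_2$ has density zero.
\end{proof}

We use these sets to write the energy as the energy of a flat interface plus nonnegative terms. On $\tK\cap B_{3/4}$ define
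\[
\kappa\coloneqq\alpha\chi_{S_{\tu}}+\beta\chi_{\tK\setminus S_{\tu}}-\frac\sigma2\big(\chi_{\p^*E_1}+\chi_{\p^*E_2}\big).
\]
Lemma~\ref{lem:separation} shows that $\kappa\geq0$ a.e., and that $\kappa\geq\beta-\sigma/2>0$ outside $\p^*E_1$. Also $\kappa\geq\alpha-\sigma$ on $S_{\tu}$.
For $\delta<t\leq1/2$ and a unit vector $\bar\nu$, let
\[
X(t,\bar\nu)\coloneqq\int_{\cC_t}\abs{\nabla^2\tu}^2+\int_{\tK\cap\cC_t}\kappa+\frac\sigma4\sum_{i=1}^2\int_{\p^*E_i\cap\cC_t}\abs{\nu_{E_i}-\bar\nu}^2.
\]
The lower bounds on $\kappa$ give
\begin{equation}\label{eq:Xcontrols}
\Hn(\tK\cap\cC_t\setminus\p^*E_1)+(\alpha-\sigma)\Hn(S_{\tu}\cap\cC_t)\lesssim X(t,\bar\nu),
\end{equation}
while~\eqref{eq:flux} and~\eqref{eq:holes} give
\begin{equation}\label{eq:identity}
\cG(\tu;\cC_t)=\sigma\abs{B'_t}+X(t,\en)+O(M^2\eps^2).
\end{equation}

\begin{remark}
The strict inequality $\alpha<2\beta$ is used only for~\eqref{eq:Xcontrols} in the jump case. If $\alpha=2\beta$, then two parallel creases cost exactly as much as one jump, and $X$ does not detect the second sheet.
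\end{remark}

\subsection{Lipschitz approximation}
The first lemma below is a form of the classical Lipschitz approximation for sets of small excess, see~\cite{Maggi}. We prove it because our sets are not minimizers.

\begin{lemma}\label{lem:lipset}
Let $E$ separate $\cC_2$ at height $1$. Then there is an $L$-Lipschitz function $f$ with
\[
\Hn(\p^*E\cap\cC_1\setminus\Gamma_f)+\int_{B'_1}\abs{\nabla f}^2\lesssim X_E\coloneqq\int_{\p^*E\cap\cC_2}\abs{\nu_E-\en}^2.
\]
\end{lemma}
\begin{proof}
All boundaries are taken within $\cC_2$. Let $h(y)\coloneqq\int_{-2}^2\chi_E(y,t)\,\mathrm{d}t-2$ and $\lambda(Y)\coloneqq\int_{\p^*E\cap\pi^{-1}(Y)}\abs{\nu_E-\en}^2$.
Then $Dh(Y)=-\int_{\p^*E\cap\pi^{-1}(Y)}\nu_E'$, so~\eqref{eq:flux} and the Cauchy--Schwarz inequality give
\[
\abs{Dh}(Y)^2\leq\lambda(Y)\big(\abs{Y}+\lambda(Y)\big).
\]
By~\eqref{eq:maximal}, if $c=c(n)$ is small, then $h$ agrees a.e.\ on $B'_1\cap\{\cM\lambda\leq c\}$ with an $L$-Lipschitz function $f$. Moreover $\abs{\{\cM\lambda>c\}}\lesssim X_E$.

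Almost every vertical line meets $\p^*E$. By the area formula and~\eqref{eq:flux}, the lines that meet it more than once have measure at most $X_E/2$. On almost every other line the only intersection is $(y,h(y))$.
There is therefore a Borel set $Y\subset B'_1$, with $\abs{B'_1\setminus Y}\lesssim X_E$, above which $\p^*E$ and $\Gamma_f$ coincide.
By~\eqref{eq:flux}, the part of $\p^*E$ above $B'_1\setminus Y$ has measure $\lesssim X_E$.
Finally, $\abs{\nabla f}\lesssim\abs{\nu_E-\en}$ a.e.\ above $Y$, and $\abs{\nabla f}\leq L$ elsewhere.
\end{proof}

The second lemma will locate the crease of a competitor. From now on, $H^2$ functions are represented so as to be continuous on almost every vertical line.

\begin{lemma}\label{lem:lipfunction}
Let $G\in H^2(\cC_{1/4})$ and $\eta>0$. There is $Y\subset B'_{1/4}$ with $\abs{B'_{1/4}\setminus Y}\lesssim\eta^{-1}\norm{G}_{H^2}$ such that $G$ is bounded by $\eta$ and is $\eta$-Lipschitz on $Y\times(-1/4,1/4)$.
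\end{lemma}
\begin{proof}
Let $F(y)\coloneqq\int_{-1/4}^{1/4}(\abs{G}+\abs{\nabla G}+\abs{\nabla^2G})(y,t)\,\mathrm{d}t$, extended by zero.
The one-dimensional Sobolev inequality gives $\abs{G}+\abs{\nabla G}\lesssim F(y)\leq\cM F(y)$ on almost every vertical line.
Apply~\eqref{eq:maximal} to $G(\cdot,t)$ for $t$ in a suitable countable dense set, and use continuity in $t$. This gives
\[
\sup\nolimits_t\abs{G(y,t)-G(z,t)}\lesssim\abs{y-z}\big(\cM F(y)+\cM F(z)\big)
\]
for $y,z$ outside a null set. Let $Y$ be $B'_{1/4}\cap\{\cM F\leq c\eta\}$ with the null sets removed, where $c=c(n)$ is small. The weak type $(1,1)$ inequality bounds its complement.
\end{proof}

\section{The limit problem and proof of regularity}\label{sec:limit}
\subsection{The limit problem}\label{sec:limitproblem}
Fix $M$, and consider $M$-nondegenerate triples $(x_k,r_k,\nu_k)$ with excess at most $\eps_k\to0$.
The objects of Section~\ref{sec:excess} now carry an index $k$. Constants in $O(\cdot)$ and $o(\cdot)$ may depend on $M$ and on fixed test functions, whereas constants in $\lesssim$ do not.

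We apply Corollary~\ref{cor:extension} to $\tu_k$ above $\Gamma_{f_k}$ and, after a reflection, below it. This gives
\begin{equation}\label{eq:twophase}
\tu_k=a_k^\pm+\sqrt{\eps_k}\,W_k^\pm\qquad\text{a.e.\ in }\cC_{1/4}\cap\{\pm(x_n-f_k(x'))>0\}\setminus\omega_k,
\end{equation}
where $\norm{W_k^\pm}_{H^2(\cC_{1/4})}\lesssim1$, $\abs{\pi(\omega_k)}=O(\eps_k)$ and $\abs{\omega_k}=o(\eps_k)$.
Comparing~\eqref{eq:twophase} with~\eqref{eq:osc} on $\cC_{1/4}\cap D_k^\pm\setminus\omega_k$, we find that
\begin{equation}\label{eq:affineparts}
\sup\nolimits_{\cC_{1/4}}\abs{a_k^\pm}=O(r_k^{-3/2}),\qquad\nabla a_k^\pm=r_k^{-1/2}R_k^\top\nabla u(p_k^\pm)+O(1).
\end{equation}
Let $\phi_k$ be $\eps_k^{-1/2}f_k$ minus its mean over $B'_{1/4}$.
After passing to a subsequence, $W_k^\pm\rightharpoonup W^\pm$ in $H^2(\cC_{1/4})$ and $\phi_k\rightharpoonup\phi$ in $H^1(B'_{1/4})$, where the limits have norms $\lesssim1$.
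We may also assume that $\abs{\nabla^2W_k^\pm}^2\mathrm{d}x$ and $\abs{\nabla\phi_k}^2\mathrm{d}x'$ converge weakly-$*$.
We call $s\in(0,1/4)$ \emph{admissible} if the limit measures do not charge $\p\cC_s$ and $\p B'_s$, respectively. All but countably many $s$ are admissible.
The limit energy is
\[
I_s(Z^+,Z^-,\psi)\coloneqq\int_{\cC_s^+}\abs{\nabla^2Z^+}^2+\int_{\cC_s^-}\abs{\nabla^2Z^-}^2+\frac\sigma2\int_{B'_s}\abs{\nabla\psi}^2.
\]

We first compare the separating boundaries with the graphs. By~\eqref{eq:excess} and~\eqref{eq:holes}, the set $\cC_{1/4}\cap\p^*E_{i,k}\setminus\Gamma_{f_k}$ has measure $O(\eps_k)$, and so does its projection.
Above the complement of this projection, the first identity in~\eqref{eq:flux} forces $\p^*E_{i,k}$ to coincide a.e.\ with $\Gamma_{f_k}$, with upward normal. Above the projection, both sets have measure $O(\eps_k)$.
Hence, for $s\in(0,1/4)$ and bounded Borel functions $\xi$ on $B'_s$,
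\begin{equation}\label{eq:graphs}
\int_{\p^*E_{i,k}\cap\cC_s}\xi(x')\,\nu'_{E_{i,k}}=-\sqrt{\eps_k}\int_{B'_s}\xi\,\nabla\phi_k+O(\eps_k),\qquad
\int_{\p^*E_{i,k}\cap\cC_s}\xi(x')=\int_{B'_s}\xi+O(\eps_k).
\end{equation}

\begin{lemma}[Lower bound]\label{lem:lower}
For every $s\in(0,1/4)$ we have $I_s(W^+,W^-,\phi)\leq\liminf_k\eps_k^{-1}X_k(s,\en)$.
\end{lemma}
\begin{proof}
By~\eqref{eq:twophase}, the functions $\eps_k^{-1/2}\chi_{\R^n\setminus\omega_k}\nabla^2\tu_k$ converge weakly in $L^2$ to $\nabla^2W^\pm$ on compact subsets of $\cC_s^\pm$. This gives the bound for the bulk terms.
For a smooth vector field $\xi$ on $\R^{n-1}$ and any unit vector $\nu$,
\[
\abs{\nu-\en}^2\geq\abs{\nu'}^2\geq-2\sqrt{\eps_k}\,\nu'\cdot\xi-\eps_k\abs{\xi}^2.
\]
Integrate this over $\p^*E_{i,k}\cap\cC_s$ with $\nu=\nu_{E_{i,k}}$, and divide by $\eps_k$. By~\eqref{eq:graphs}, the right-hand side tends to $\int_{B'_s}(2\nabla\phi\cdot\xi-\abs{\xi}^2)$. Now let $\xi\to\nabla\phi$ in $L^2$.
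\end{proof}

\begin{lemma}[Upper bound]\label{lem:upperlimit}
Let $s$ be admissible, let $Z^\pm-W^\pm\in C_0^\infty(\cC_s)$, and let $\psi-\phi\in C_0^\infty(B'_s)$. If $\sigma<\alpha$, assume that $\psi=\phi$. Then
\[
\limsup\nolimits_k\eps_k^{-1}X_k(s,\en)\leq I_s(Z^+,Z^-,\psi).
\]
Moreover, if $\sigma<\alpha$, then $\phi$ is affine.
\end{lemma}
\begin{proof}
Take $s'$, $s''$ and $\zeta$ as in~\eqref{eq:cutoff}, and put $Z_k^\pm\coloneqq\zeta Z^\pm+(1-\zeta)W_k^\pm$.
The competitor $v_k\in\cA(\cC_{1/4})$ is
\[
v_k\coloneqq a_k^\pm+\sqrt{\eps_k}\,Z_k^\pm\qquad\text{on }\{\pm(x_n-h_k(x'))>0\}.
\]
We shall construct $h_k\in H^1(B'_{1/4})$, tending uniformly to zero, such that
\begin{subequations}\label{eq:hk}
\begin{gather}
\limsup_{s''\downarrow s}\limsup_{k\to\infty}\frac1{\eps_k}\int_{B'_{s''}}\abs{\nabla h_k}^2\leq\int_{B'_s}\abs{\nabla\psi}^2,\label{eq:hk1}\\
\int_{B'_{1/4}\setminus B'_{s'}}\abs{h_k-f_k}+(\alpha-\sigma)\Hn(S_{v_k})=o(\eps_k).\label{eq:hk2}
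\end{gather}
\end{subequations}

\emph{Step~1. The interface when $\sigma=\alpha$.}
Let $h_k$ be the truncation at $\pm\delta_k$ of $f_k+\sqrt{\eps_k}\,\zeta(\cdot,0)(\psi-\phi_k)$.
It equals $f_k$ outside $B'_{s'}$, so~\eqref{eq:hk2} holds.
On $B'_s$ we have $\abs{\nabla h_k}^2\leq\eps_k\abs{\nabla\psi}^2$, and outside $B'_s$ we have
\[
\eps_k^{-1}\abs{\nabla h_k}^2\lesssim\abs{\nabla\phi_k}^2+\abs{\nabla\phi}^2+\abs{\nabla\zeta}^2\abs{\phi-\phi_k}^2.
\]
Since $\phi_k\to\phi$ in $L^2$ and $s$ is admissible,~\eqref{eq:hk1} follows.

\emph{Step~2. The interface when $\sigma<\alpha$.}
This is the crease case, so~\eqref{eq:affineparts} gives $J_k\coloneqq\abs{\nabla a_k^+-\nabla a_k^-}\geq r_k^{-1/2}/(2M)\geq\eps_k^{-2}/(2M)$ for large $k$. Define
\[
A_k\coloneqq\frac{a_k^+-a_k^-}{J_k},\qquad G_k^0\coloneqq\frac{\sqrt{\eps_k}}{J_k}(W_k^+-W_k^-),\qquad G_k^1\coloneqq\frac{\sqrt{\eps_k}}{J_k}(Z_k^+-Z_k^-).
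\]
Then $\abs{\nabla A_k}=1$ and $\norm{G_k^j}_{H^2}=O(\eps_k^{5/2})$.
By Lemma~\ref{lem:lipfunction}, there is $Y_k\subset B'_{1/4}$, with complement of measure $O(\eps_k^{3/2})$, above which both $G_k^j$ are bounded by $\eps_k$ and are $\eps_k$-Lipschitz.

Remove from $Y_k$ the projections of $\omega_k$ and of $S_{\tu_k}\cap B_1$, and a suitable null set, and call the result $Y_k^0$.
Since $\sigma<\alpha$, the bound~\eqref{eq:excess} shows that its complement has measure $O(\eps_k)$.
On the vertical lines above $Y_k^0$, the function $\tu_k$ is continuous and~\eqref{eq:twophase} holds. Hence
\begin{equation}\label{eq:match}
(A_k+G_k^0)(y,f_k(y))=0\qquad\forall y\in Y_k^0.
\end{equation}
In particular $\abs{A_k(\cdot,0)}\leq\delta_k+\eps_k$ on $Y_k^0$. By~\eqref{eq:remez}, the coefficients of $A_k(\cdot,0)$ tend to zero.
We can therefore write $A_k(x)=c_k(x_n-b_k(x'))$, where $\abs{c_k}\to1$ and $b_k$ is affine with coefficients tending to zero.

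For $y\in Y_k$ and large $k$, the function $(A_k+G_k^j)(y,\cdot)$ is strictly monotone and has exactly one zero $h_k^j(y)$ in $(-1/4,1/4)$. This zero satisfies
\[
h_k^j(y)-b_k(y)=-c_k^{-1}G_k^j(y,h_k^j(y)).
\]
It follows that $h_k^j-b_k$ has supremum and Lipschitz constant $O(\eps_k)$ on $Y_k$. We extend it to $B'_{1/4}$ with the same bounds, and set $h_k\coloneqq h_k^1$.

By~\eqref{eq:match}, $f_k=h_k^0$ on $Y_k^0$. Thus $\nabla\phi_k=\eps_k^{-1/2}\nabla b_k+o(1)$ a.e.\ on $Y_k^0$.
Since $\chi_{Y_k^0}\nabla\phi_k\rightharpoonup\nabla\phi$, the function $\phi$ is affine and $\eps_k^{-1/2}\nabla b_k\to\nabla\phi$.
Hence $\eps_k^{-1/2}\nabla h_k\to\nabla\phi$ in $L^\infty$, which gives~\eqref{eq:hk1}.

Above the complement of $B'_{s'}$ we have $G_k^1=G_k^0$, so $h_k=f_k$ a.e.\ on $Y_k^0\setminus B'_{s'}$. Both functions tend uniformly to zero, so the integral in~\eqref{eq:hk2} is $o(\eps_k)$.
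Finally, the two traces of $v_k$ on the Lipschitz graph of $h_k$ agree a.e.\ above $Y_k$, by the definition of $h_k^1$. Thus $\Hn(S_{v_k})=O(\eps_k^{3/2})$, and~\eqref{eq:hk2} is proved.

\emph{Step~3. Comparison of the energies.}
In $\cC_{s''}\setminus\cC_{s'}$, and for large $k$, the functions $v_k$ and $\tu_k$ differ only in $\omega_k$ and between the two graphs over $B'_{s''}\setminus B'_{s'}$. This set has volume $o(\eps_k)$.
By~\eqref{eq:affineparts}, the fidelity term of $v_k$ is $O(r_k)=o(\eps_k)$.
Up to a null set, $\Sigma_{v_k}$ lies in the reduced boundary of the subgraph of $h_k$, whose area element is at most $1+\frac12\abs{\nabla h_k}^2$.
Lemma~\ref{lem:comparison} and~\eqref{eq:hk2} therefore give $t_k\in(s',s'')$ such that
\[
\cG(\tu_k;\cC_{t_k})\leq\sigma\abs{B'_{t_k}}+\int_{\cC_{s''}}\abs{\nabla^2v_k}^2+\frac\sigma2\int_{B'_{s''}}\abs{\nabla h_k}^2+o(\eps_k).
\]
By~\eqref{eq:identity}, the left-hand side is at least $\sigma\abs{B'_{t_k}}+X_k(s,\en)-o(\eps_k)$.
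Since $Z_k^\pm=Z^\pm$ on $\cC_s$ and $h_k\to0$ uniformly, $\eps_k^{-1}\int_{\cC_s}\abs{\nabla^2v_k}^2$ tends to the bulk part of $I_s(Z^+,Z^-,\psi)$.
We divide by $\eps_k$, let $k\to\infty$, and then let $s''\downarrow s$ using~\eqref{eq:cutoff} and~\eqref{eq:hk1}.
\end{proof}

\paragraph{Limit problem.}
Lemmas~\ref{lem:lower} and~\ref{lem:upperlimit} show that $\phi$ is harmonic in $B'_{1/4}$ in all cases, and that
\[
\int_{\cC_{1/4}^\pm}\nabla^2W^\pm:\nabla^2\varphi=0\qquad\forall\varphi\in C_0^\infty(\cC_{1/4}).
\]
This is the biharmonic equation with natural boundary conditions on $\{x_n=0\}$.
The form has constant coefficients and is coercive on $H^2$ modulo affine functions. Its solutions are thus smooth up to the flat boundary, with the usual local estimates; see~\cite[Sections~9 and~10]{Agmon}. In particular,
\begin{equation}\label{eq:limitreg}
\sup\nolimits_{\cC_{1/8}^\pm}\abs{\nabla^2W^\pm}+\sup\nolimits_{B'_{1/8}}\abs{\nabla^2\phi}\lesssim1.
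\end{equation}

\subsection{Decay of the excess and proof of Theorem~\ref{thm:main}}

\begin{theorem}[Decay of the excess]\label{thm:decay}
There is $\tau\in(0,1/40)$ such that, for each $M\geq1$, some $\eps_M>0$ has the following property.
If $(x,r,\nu)$ is $M$-nondegenerate with excess at most $\eps\leq\eps_M$, then there is a unit vector $\hat\nu$ with $\abs{\hat\nu-\nu}\leq\eps^{1/3}$ such that $(x,\tau r,\hat\nu)$ has excess at most $\tau^{1/4}\eps$.
\end{theorem}
\begin{proof}
Fix $\tau$ and suppose that the statement fails for some $M$. We obtain a sequence of counterexamples to which Section~\ref{sec:limitproblem} applies.
Choose an admissible $s\in(4\tau,5\tau)$, let $d$ be the mean of $\nabla\phi$ over $B'_s$, and put
\[
\bar\nu_k\coloneqq\frac{(-\sqrt{\eps_k}\,d,\,1)}{\sqrt{1+\eps_k\abs{d}^2}}.
\]
For every unit vector $\nu$ we have $\abs{\nu-\bar\nu_k}^2-\abs{\nu-\en}^2=2\nu\cdot(\en-\bar\nu_k)$. We integrate this over $\p^*E_{i,k}\cap\cC_s$ and use~\eqref{eq:flux} and~\eqref{eq:graphs}, which gives
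\[
X_k(s,\bar\nu_k)=X_k(s,\en)-\frac\sigma2\,\eps_k\abs{B'_s}\abs{d}^2+o(\eps_k).
\]
Lemma~\ref{lem:upperlimit}, with $Z^\pm=W^\pm$ and $\psi=\phi$, and the bound~\eqref{eq:limitreg} now yield
\[
\limsup_{k\to\infty}\frac{X_k(s,\bar\nu_k)}{\eps_k}\leq\int_{\cC_s^+}\abs{\nabla^2W^+}^2+\int_{\cC_s^-}\abs{\nabla^2W^-}^2+\frac\sigma2\int_{B'_s}\abs{\nabla\phi-d}^2\lesssim\tau^n.
\]
The cylinder of radius and half-height $2\tau$ with axis $\bar\nu_k$ is contained in $\cC_s$. For large $k$, the set $E_{1,k}$ separates it at height $\tau$, because $\delta_k\to0$ and $\bar\nu_k\to\en$.
We dilate by $1/\tau$ and apply Lemma~\ref{lem:lipset} in the rotated coordinates.
Together with~\eqref{eq:Xcontrols}, this gives an $L$-Lipschitz function for which the left-hand side of~\eqref{eq:excess}, for the triple $(x_k,\tau r_k,R_k\bar\nu_k)$, is
\[
\lesssim\tau^{1-n}X_k(s,\bar\nu_k)\lesssim\tau\eps_k.
\]
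The constant is independent of $\tau$ and $M$. We fix $\tau$ so small that this bound is at most $\tau^{1/4}\eps_k$.
Since $\tau r_k\leq(\tau^{1/4}\eps_k)^4$ and $\abs{\bar\nu_k-\en}=O(\sqrt{\eps_k})$, we reach a contradiction for large $k$.
\end{proof}

\noindent\emph{Proof of Theorem~\ref{thm:main}.}
We use the crease case for part~(i) and the jump case for part~(ii).

\emph{Step~1. The initial scale.}
By rectifiability and the density theorems for Hausdorff measures~\cite[Chapter~2]{AFP}, almost every point $x_0$ under consideration belongs to $K$ and lies on a $C^1$ hypersurface $\Gamma$, with normal $\nu_0$ at $x_0$, such that
\[
\int_{B(x_0,r)}\abs{\nabla^2u}^2+\Hn(K\cap B(x_0,r)\setminus\Gamma)+(\alpha-\sigma)\Hn(S_u\cap B(x_0,r))=o(r^{n-1}).
\]
We may also assume that the traces $u^\pm$ and $\nabla u^\pm$ at $x_0$ exist and are finite. They satisfy $u^+\neq u^-$ in the jump case and $\nabla u^+\neq\nabla u^-$ in the crease case.
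Choose $M\geq4$ such that $\abs{u^\pm}+\abs{\nabla u^\pm}\leq M/4$ and the relevant difference is at least $4/M$.

Fix a small $\eps_0\leq\eps_M$. For all sufficiently small $r_0$, every triple $(x,r_0,\nu_0)$ with $x\in K_0\coloneqq K\cap B(x_0,r_0/10)$ has excess at most $\eps_0$.
The sets $x+r_0RD^\pm$ contain the balls $B(x_0\pm r_0\nu_0/2,r_0/10)$. By~\eqref{eq:osc}, the values of $u$ and $\nabla u$ at $x\pm r_0\nu_0/2$ thus tend to the traces at $x_0$ as $r_0\to0$, uniformly in $x$.
So these triples are $(M/2)$-nondegenerate for small $r_0$.

\emph{Step~2. Iteration.}
Let $r_j=\tau^jr_0$ and $\eps_j=\tau^{j/4}\eps_0$. The corresponding heights in Lemma~\ref{lem:height} are $\delta_j=\tau^{j\gamma}\delta_0$.
We claim that for each $x\in K_0$ there are unit vectors $\nu_j$, with $\abs{\nu_{j+1}-\nu_j}\leq\eps_j^{1/3}$, such that $(x,r_j,\nu_j)$ is $M$-nondegenerate with excess at most $\eps_j$.
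By Theorem~\ref{thm:decay}, only nondegeneracy has to be checked in the induction.
If $\eps_0$ is small, then the points $x\pm r_{j+1}\nu_{j+1}/2$ lie in the regions where~\eqref{eq:osc} holds at step $j$.
The values of $u$ and $\nabla u$ at the reference points therefore change by $\lesssim r_j^{1/2}+Mr_j$ at that step. The sum of these changes is less than $1/(2M)$ if $r_0$ is small, which proves the claim.

\emph{Step~3. The set $K$ is a graph.}
The vectors $\nu_j$ converge to a unit vector $\nu(x)$, and $\abs{\nu(x)-\nu_j}\lesssim\delta_j$.
Given $z\in K_0\setminus\{x\}$, apply Lemma~\ref{lem:height} at the step for which $r_{j+1}\leq2\abs{z-x}<r_j$. We get
\begin{equation}\label{eq:taylor}
\abs{(z-x)\cdot\nu(x)}\lesssim\delta_0r_0^{-\gamma}\abs{z-x}^{1+\gamma},\qquad\abs{\nu(x)-\nu_0}\lesssim\delta_0\qquad\forall x,z\in K_0.
\end{equation}
Take coordinates with $x_0=0$ and $\nu_0=\en$. If $\eps_0$ is small, then~\eqref{eq:taylor} shows that $K_0$ is the graph of a $\frac12$-Lipschitz function $F$ over a set $P\ni0$. The set $P\cap\overline{B'_{r_0/20}}$ is closed.

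We show that $B'_{r_0/40}\subset P$. Otherwise, take $y_1\in B'_{r_0/40}\setminus P$, let $y\in P$ be a point nearest to $y_1$, and put $x=(y,F(y))$.
For large $j$, the point of the segment $[y,y_1]$ at distance $r_j/8$ from $y$ is at distance $r_j/8$ from $P$. It is the projection of a point of the disc $(x+\nu_j^\perp)\cap B(x,r_j/4)$.
On the other hand, in the rescaled coordinates of step $j$, almost every vertical line through $B'_{1/2}$ meets $\p^*E_1$ at a height of at most $\delta_j$. By~\eqref{eq:holes}, all these lines meet $\tK$ there, except for a set of measure $\lesssim M^2\eps_j^2$.
Every point of the disc is therefore at distance $o(r_j)$ from $K_0$, which is a contradiction.

By~\eqref{eq:taylor}, the function $F$ has a first-order expansion at each $y\in B'_{r_0/40}$ with remainder $O(\abs{z-y}^{1+\gamma})$, uniformly in $y$. Hence $F$ is of class $C^{1,\gamma}$ near the origin.

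\emph{Step~4. The function near $K$.}
The two sides of $K$ near $x_0$ are Lipschitz domains. By~\eqref{eq:upper} and Morrey's theorem, $u$ is of class $C^{1,1/2}$ up to $K$ from each side. So $x_0$ is regular, and the traces are continuous along $K$.
In the jump case, $u^+\neq u^-$ near $x_0$, and hence $K=S_u$ there.

In the crease case with $\beta<\alpha$, Step~2 shows that $S_u$ has density zero at every point of $K_0$. Near $x_0$, the set $S_u=\{u^+\neq u^-\}$ is relatively open in $K$, so it is empty and $u$ is continuous.
The vector $\nabla u^+-\nabla u^-$ is then normal to $K$. It is nonzero near $x_0$ and of class $C^{0,1/2}$, so $K$ is of class $C^{1,1/2}$ there.

This proves~(i) and~(ii). The last assertion follows because the regular points form a relatively open subset of $K$, and $\Hn(K\setminus\Sigma_u)=0$ by Lemma~\ref{lem:density}.\qed

\begin{thebibliography}{99}\small
\bibitem{Agmon} S.~Agmon, \emph{Lectures on Elliptic Boundary Value Problems}, Van Nostrand, 1965.
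\bibitem{AFM} L.~Ambrosio, L.~Faina and R.~March, Variational approximation of a second order free discontinuity problem in computer vision, \emph{SIAM J. Math. Anal.} 32 (2001), 1171--1197.
\bibitem{AFP97} L.~Ambrosio, N.~Fusco and D.~Pallara, Partial regularity of free discontinuity sets, II, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 24 (1997), 39--62.
\bibitem{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.
\bibitem{BIL} J.-F.~Babadjian, F.~Iurlano and A.~Lemenant, Partial regularity for the crack set minimizing the two-dimensional Griffith energy, \emph{J. Eur. Math. Soc.} 24 (2022).
\bibitem{BZ} A.~Blake and A.~Zisserman, \emph{Visual Reconstruction}, MIT Press, 1987.
\bibitem{Bonnet} A.~Bonnet, On the regularity of edges in image segmentation, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 13 (1996), 485--528.
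\bibitem{CCS} F.~Cagnetti, A.~Chambolle and L.~Scardia, Korn and Poincar\'e--Korn inequalities for functions with a small jump set, \emph{Math. Ann.} 383 (2022).
\bibitem{CLT96} M.~Carriero, A.~Leaci and F.~Tomarelli, A second order model in image segmentation: Blake \& Zisserman functional, in \emph{Variational Methods for Discontinuous Structures}, Birkh\"auser, 1996, 57--72.
\bibitem{CLT97} M.~Carriero, A.~Leaci and F.~Tomarelli, Strong minimizers of Blake \& Zisserman functional, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 25 (1997), 257--285.
\bibitem{CLT08} M.~Carriero, A.~Leaci and F.~Tomarelli, Euler equations for Blake and Zisserman functional, \emph{Calc. Var. Partial Differential Equations} 32 (2008), 81--110.
\bibitem{CLT11} M.~Carriero, A.~Leaci and F.~Tomarelli, Uniform density estimates for Blake \& Zisserman functional, \emph{Discrete Contin. Dyn. Syst.} 31 (2011).
\bibitem{CLT15} M.~Carriero, A.~Leaci and F.~Tomarelli, A survey on the Blake--Zisserman functional, \emph{Milan J. Math.} 83 (2015), 397--420.
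\bibitem{CCF} A.~Chambolle, S.~Conti and G.~Francfort, Korn--Poincar\'e inequalities for functions with a small jump set, \emph{Indiana Univ. Math. J.} 65 (2016).
\bibitem{CCI} A.~Chambolle, S.~Conti and F.~Iurlano, Approximation of functions with small jump sets and existence of strong minimizers of Griffith's energy, \emph{J. Math. Pures Appl.} 128 (2019); arXiv:1710.01929.
\bibitem{CFI} S.~Conti, M.~Focardi and F.~Iurlano, Integral representation for functionals defined on $SBD^p$ in dimension two, \emph{Arch. Ration. Mech. Anal.} 223 (2017); arXiv:1510.00145.
\bibitem{DFT} G.~Dal~Maso, G.~Francfort and R.~Toader, Quasistatic crack growth in nonlinear elasticity, \emph{Arch. Ration. Mech. Anal.} 176 (2005), 165--225.
\bibitem{David96} G.~David, $C^1$-arcs for minimizers of the Mumford--Shah functional, \emph{SIAM J. Appl. Math.} 56 (1996), 783--888.
\bibitem{Deangelis} F.~Deangelis, Solution of the Mumford--Shah conjecture, arXiv:2609.26732, 2026.
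\bibitem{DCL} E.~De~Giorgi, M.~Carriero and A.~Leaci, Existence theorem for a minimum problem with free discontinuity set, \emph{Arch. Ration. Mech. Anal.} 108 (1989), 195--218.
\bibitem{FLS} M.~Friedrich, C.~Labourie and K.~Stinson, On regularity for Griffith almost-minimizers in the plane, preprint, 2023.
\bibitem{KS} E.~L.~Kawecki and I.~Smears, Convergence of adaptive discontinuous Galerkin and $C^0$-interior penalty finite element methods for Hamilton--Jacobi--Bellman and Isaacs equations, arXiv:2006.07215, 2020.
\bibitem{KG} C.~Kreuzer and E.~H.~Georgoulis, Convergence of adaptive discontinuous Galerkin methods, \emph{Math. Comp.} 87 (2018), 2611--2640; corrected version, arXiv:1909.12665.
\bibitem{Labourie} C.~Labourie, Uniform rectifiability of brittle fractures in linear elasticity, arXiv:2602.20381, 2026.
\bibitem{LL} C.~Labourie and A.~Lemenant, Epsilon-regularity for Griffith almost-minimizers in any dimension under a separating condition, \emph{Arch. Ration. Mech. Anal.} 247 (2023).
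\bibitem{Maggi} F.~Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.
\bibitem{MSV} P.~Morin, K.~G.~Siebert and A.~Veeser, A basic convergence result for conforming adaptive finite elements, \emph{Math. Models Methods Appl. Sci.} 18 (2008), 707--737.
\bibitem{Rigot} S.~Rigot, Big pieces of $C^{1,\alpha}$-graphs for minimizers of the Mumford--Shah functional, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 29 (2000).
\bibitem{Stein} E.~M.~Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.
\end{thebibliography}
\end{document}
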